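\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{{\bf u}}
\newcommand{\bU}{{\bf U}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Small Data Blow-up for the Radiative Euler Equations]{Blow-up from Small Smooth Data for the Three-Dimensional Radiative Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

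\begin{abstract}
This paper concerns the compressible Euler equations coupled with an elliptic equation for the radiative heat flux. In one space dimension, radiation prevents small smooth solutions from breaking down, and it has been expected to do so in several dimensions as well. We show that this is false in $\R^3$. For every adiabatic exponent and all values of the radiation constants, there are smooth compactly supported perturbations of a constant state, arbitrarily small in any prescribed Sobolev norm, whose solutions blow up in finite time. The blow-up is stable under axisymmetric perturbations. In our construction a weak vortex ejects a very thin jet, and the jet emits sound of too high a frequency for radiation to damp it. The main ingredients are a solvability theorem, with polynomial bounds, for the linearization at such a strongly unstable flow, and a substitute for finite speed of propagation in the presence of the nonlocal radiation field.
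\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

An inviscid gas which exchanges energy with a radiation field is commonly modelled by the radiative Euler equations, cf. \cite{LCG,ZZ}:
\begin{equation}\label{RE}
\begin{aligned}
\rho_t+\dv(\rho\bu)&=0,\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla p&=0,\\
(\rho\mathscr E)_t+\dv(\rho\mathscr E\bu+p\bu)+\dv{\bf q}&=0,\\
-\nabla\dv{\bf q}+a{\bf q}+b\nabla\theta^4&=0.
\end{aligned}
\end{equation}
The unknowns are the density $\rho$, the velocity $\bu$, the temperature $\theta$ and the radiative flux ${\bf q}$, and $a,b$ are positive constants. The gas is ideal and polytropic:
\[
p=\rho\theta,\qquad \mathscr E=c_v\theta+\tfrac12|\bu|^2,\qquad c_v=\frac1{\gamma-1},\qquad \gamma>1.
\]
We study the Cauchy problem in $\R^3$ with data $(\rho_0,\bu_0,\theta_0)$ close to $(1,0,1)$. Normalizing the gas constant and the equilibrium in this way only changes $a$ and $b$. The last equation gives
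\begin{equation}\label{YB}
\dv{\bf q}=B\theta^4,\qquad B=b(1-Y),\qquad Y=a(a-\Delta)^{-1},
\end{equation}
where $Y$ is the convolution with $ae^{-\sqrt a|X|}/(4\pi|X|)$.

Without radiation, small smooth solutions break down; see Sideris \cite{Sid} and, for a recent general result, \cite{KWYY}. Radiation damps both sound waves and temperature fluctuations. In one dimension there are no other modes, and small smooth data give global solutions \cite{KNN}. The one-dimensional theory now extends to the stability of generic Riemann solutions \cite{CE}. For large data, shocks can form, while Zhang and Zhao \cite{ZZ} obtained global solutions on the circle after adding viscosity and heat conduction. With viscosity, small solutions are also global in $\R^3$ \cite{GZZ}.

For \eqref{RE} itself in several dimensions, the absence of a global theory is pointed out in \cite{ZZ}. Zhao and Zhu \cite{ZhZ} state the expectation that radiation guarantees global regularity for small data, and list its justification among the main problems for this system. They confirm it for spherically symmetric flows in a bounded shell. Such flows have no vorticity. The question is therefore whether every sufficiently small and smooth perturbation of a constant state in $\R^3$ gives a global smooth solution. We answer it in the negative.

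A flow is called axisymmetric if it is invariant under rotations about the vertical axis; swirl is allowed.

\begin{theorem}\label{main}
Let $\gamma>1$, $a,b>0$, and let $s\ge5$ be an integer. For every sufficiently small $\eps>0$ there is a nonempty set $\mathcal O_\eps$, open in the space of axisymmetric perturbations $(\rho_0-1,\bu_0,\theta_0-1)\in H^s(\R^3)$, with the following properties. Each element satisfies
\[
\|(\rho_0-1,\bu_0,\theta_0-1)\|_{H^s(\R^3)}\le\eps^{1/5},
\]
and the corresponding solution of \eqref{RE} has a finite lifespan $T_*$. More precisely,
\[
0<T_*-\eps^{-1}|\ln\eps|^{-1/2}\le1,\qquad
\limsup_{t\uparrow T_*}\|(\ln\rho,\bu,\ln\theta)(t)\|_{W^{1,\infty}}=\infty .
\]
\end{theorem}

\begin{remark} We add some comments on Theorem \ref{main}.
\begin{itemize}
\item By density, $\mathcal O_\eps$ contains elements of $C_c^\infty(\R^3)$. Hence no smallness condition in any $H^s$ implies global regularity.
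\item Before it breaks down, the solution stays uniformly close to the constant state for a long time while its gradient becomes arbitrarily large; see Lemma \ref{jet}.
\item The last step of the proof is by contradiction, and we do not identify the type of the first singularity. The construction uses swirl and says nothing about two dimensions.
\end{itemize}
\end{remark}

We now describe the difficulties and the ideas used to overcome them. Since $B$ is bounded, radiation damps sound at a bounded rate, whatever the frequency. A sound wave with a large gradient should thus break. Small data contain no such wave, so the flow has to produce it. We start from a vortex column with velocity of order $\eps$ which violates Rayleigh's centrifugal criterion. The growth rate of this instability does not decrease at high vertical frequency. It therefore turns a seed which is small in every norm into a radial jet of speed $\delta=\eps^3$ and thickness $\lambda^{-1}$, where $\lambda$ is a large power of $1/\eps$. The jet has a Kelvin--Helmholtz instability with rate of order $\delta\lambda$, which radiates sound by Lighthill's mechanism \cite{Lig}. We construct these stages to arbitrary order by an iteration in the spirit of Grenier \cite{Gre}.

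The first difficulty is that, while the jet forms, errors may be amplified by $\exp(\delta\lambda)$ or more. No approximation of finite order can then be justified through the initial value problem. We leave the initial data free instead, and show that the linearized system has \emph{some} solution with polynomial bounds. By duality this is an estimate for functions with compact support in time. Written for the Lagrangian displacement \cite{FR}, the system is elliptic in time at low temporal frequencies and hyperbolic at high ones, and we use a different multiplier in each region.

The idea of choosing the past history of a perturbation by means of a one-sided bound on the pressure Hessian comes from OpenAI's construction of blow-up for the incompressible Euler equations, presented in \cite{Zhe}. For the amplification of each scale by the preceding one, see also \cite{CMZ,ABC}. We use no result of these papers. The low Mach number limit holds only before the incompressible blow-up time, so it does not transfer their singularities to \eqref{RE}.

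The second difficulty is that we lose all control of the jet long before the sound wave breaks. Sideris' method \cite{Sid} requires a quiet gas ahead of the acoustic front and a lower bound for the entropy behind it. Here radiation from the uncontrolled region acts everywhere at once, and it may lower the entropy. We let the front advance with an additional speed proportional to the radiated power. For axisymmetric flows this makes the singularity of the radiation field at the front integrable, while the total additional displacement is small. We then modify Sideris' functional so that gas of low entropy contributes with the right sign.

Section 2 contains the proof of Theorem \ref{main}. A lemma on parallel shear flows is proved in the appendix.

\medskip
\noindent\textit{Notations.} We write $X=(x,z)\in\R^2\times\R$, $r=|x|$, $c=\sqrt\gamma$ and $c_p=c_v+1$. We fix a smooth even function $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Positive constants $C,c_0$ do not depend on $\eps$, and $o(1)$ refers to $\eps\to0$. Both $f\lesssim g$ and $f=O(g)$ mean that, for every $\nu>0$, $|f|\le\eps^{-\nu}g$ when $\eps$ is small enough; thus they ignore powers of $|\ln\eps|$. A quantity is \emph{negligible} if it is $O(\eps^j)$ for every $j$. The $L^2$ norm is $\|\cdot\|$.

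\section{The proof of Theorem \ref{main}}

In the variables $\bu$, $\alpha=\ln\rho$, $\beta=\ln\theta$, system \eqref{RE} is symmetric hyperbolic, and $B$ is bounded on $H^s$ and on $L^\infty$. The standard theory \cite{Kato,Maj} gives the following.

\begin{lemma}[Local existence]\label{local}
For $(\bu_0,\alpha_0,\beta_0)\in H^s$, $s\ge3$, there is a unique maximal solution in $C([0,T_*);H^s)$. It depends continuously on the data on compact time intervals, and it preserves axisymmetry. If $T_*<\infty$, then $\|(\bu,\alpha,\beta)(t)\|_{W^{1,\infty}}$ is unbounded as $t\uparrow T_*$.
\end{lemma}

Our parameters are
\begin{equation}\label{par}
\begin{gathered}
M=|\ln\eps|^4,\qquad N=\eps\sqrt M,\qquad T=\eps^{-1}|\ln\eps|^{-1/2},\qquad L=\eps^{-3/2},\\
\delta=\eps^3,\qquad \eta=\delta^{k_0},\qquad \lambda=\eta^{-k_1}.
\end{gathered}
\end{equation}
Thus $\eps T\to0$, while $e^{-NT}$ is negligible. We fix first $k_0$ and then $k_1$ large. The exponents in the factors $\delta^{-C}$ below do not depend on them. A large integer $n$, the order of approximation, is fixed in Section \ref{s:exact}, and $\eps$ is chosen last. We translate time so that the data are given at $t=-T$.

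Let $\Gamma_*\ge0$ be smooth and nonincreasing, constant on $(-\infty,-4]$ and zero on $[4,\infty)$, with $(\Gamma_*^2)'\ge-1$ and $\Gamma_*^2(y)=2-y$ on $[-1,1]$. Let $\chi_0$ be smooth and nondecreasing, zero for $r\le1/2$ and one for $r\ge3/4$. Put
\[
\Gamma(r)=\eps\chi_0(r)\Gamma_*\big(M(r^4-1)/4\big),\qquad \Phi=r^{-3}(\Gamma^2)',\qquad P_c(r)=-\int_r^\infty\frac{\Gamma^2(r')}{r'^3}\,dr'.
\]
Then
\begin{equation}\label{Phi}
-N^2\le\Phi\le C\eps^2,\qquad |\partial^j\Phi|\le C_j\eps^2M^{j+1},\qquad \Phi=-N^2\ \text{ for }|r-1|\le\frac1{2M}.
\end{equation}
Let $\ell_0(r)$ be smooth, with $0\le\ell_0'\le1$, equal to $r$ on $[1/4,3]$, and constant near $0$ and for $r\ge4$.

Angular momentum is transported by axisymmetric flows. We therefore look for
\[
\bu=v+\ell_2\Gamma(\ell_1)\frac{x^\perp}{r^2},
\]
where $v=v_re_r+v_ze_z$ and $\ell=(\ell_1,\ell_2)$ is a pair of transported scalars. Set
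\[
D=\partial_t+v\cdot\nabla,\qquad P=\alpha+\beta,\qquad F(x,\ell)=\ell_2^2\Gamma(\ell_1)^2r^{-3}e_r .
\]
We obtain a solution of \eqref{RE} from every solution $U=(v,\alpha,\beta,\ell)$ of
\begin{equation}\label{red}
\cE(U):=\begin{pmatrix}Dv+e^\beta\nabla P-F(x,\ell)\\ D\alpha+\dv v\\ c_vD\beta+\dv v+e^{-P}Be^{4\beta}\\ D\ell\end{pmatrix}=0
\end{equation}
which is equivariant under the orthogonal group of the $x$-plane. Unknowns and right-hand sides for \eqref{red} will always have this symmetry. We shall have $|\ell_1-\ell_0|\le1/8$, so that $F$ is smooth and supported in a fixed annulus. The column $U_c=(0,P_c,0,(\ell_0,1))$ is a steady solution. Its truncation is
\[
U_0=(0,P_0,0,(\ell_0,\chi_L)),\qquad \chi_L=\chi(z/L),\qquad P_0=\chi_L^2P_c .
\]

\begin{lemma}[Construction and breakdown]\label{key}
For small $\eps$ there are $t_1\in[-1,0]$ and a function $U^a$ on $[-T,0]\times\R^3$ with the following properties.
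\begin{itemize}
\item[(i)] System \eqref{red} has a solution $U$ on $[-T,0]$ with $\|U(-T)-U_0\|_{H^s}\le\lambda^{-10}$ and $\|(U-U^a)(t)\|_{C^3}\le\lambda^{-10}$ for $t_1\le t\le0$.
\item[(ii)] An axisymmetric $H^s$ solution $(\bu,\alpha,\beta)$ of \eqref{RE} which, for $t_1\le t\le0$, is within $\lambda^{-1}$ in $C^3(\R^3)$ of the flow represented by $U^a$ cannot be continued up to $t=1$.
\end{itemize}
\end{lemma}

The flow represented by $U_0$ differs from the constant state by $O(\eps L^{1/2})=O(\eps^{1/4})$ in $H^s$. Theorem \ref{main} thus follows from Lemmas \ref{local} and \ref{key}, with $\mathcal O_\eps$ a small neighborhood of the datum represented by $U(-T)$.

We construct $U^a$ in Sections \ref{s:col}--\ref{s:KH}. We prove (i) in Sections \ref{s:lin}--\ref{s:exact}, and (ii) in Sections \ref{s:front}--\ref{s:blow}. Sobolev norms of residuals are taken in space and time.

\subsection{The ends of the vortex column}\label{s:col}

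We first correct the error made by truncating the column.

\begin{lemma}\label{ends}
There is $V_e$ on $[-T,0]\times\R^3$, with $V_e(-T)=0$ and $\|\cE(U_0+V_e)\|_{H^n}\le\eps^n$, which satisfies the following bound with $A=\eps^{5/2}$, for all $i,j,k$:
\begin{equation}\label{size1}
\|\partial_t^i(L\partial_z)^jV(t,\cdot,z)\|_{H^k(\R^2)}\lesssim A\exp\big(-\tfrac12\sqrt a\operatorname{dist}(|z|,[L,2L])\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof, a function satisfying \eqref{size1} is said to have size $A$. The operator $Y$ preserves sizes, and $\cE(U_0)=(\partial_zP_0e_z,0,0,0)$ has size $\eps^2/L$. Let $\cL_e$ be the linearization at $U_0$ with all $z$-derivatives deleted, including those falling on $U_0$, and with $Y$ replaced by $Y_x=a(a-\Delta_x)^{-1}$.

Consider $\cL_eV=f$, $V(-T)=0$, where $V=(v,\alpha,\beta,\ell)$ and $z$ is a parameter. The second equation gives
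\[
v_r=r^{-1}e^{-P_0}\int_0^re^{P_0}(f_2-\partial_t\alpha)\,r'dr' .
\]
Inserting this into $\partial_t\ell+(\ell_0'v_r,0)=f_4$ and integrating in time, we get
\[
\|\ell\|_{H^k}\lesssim\|\alpha\|_{H^k}+\int_{-T}^t\|f\|_{H^k}.
\]
Apart from zero-order terms with coefficients $O(\eps^2)$, which include $F_\ell\ell$, the equations for $(v,\alpha,\beta)$ have constant coefficients and do not increase $\int(|v|^2+\alpha^2+c_v\beta^2)dx$. Since $\eps^2T\le\eps$, Gronwall's inequality bounds $\|V\|_{H^k}$ by $O(T)\sup\|f\|_{H^k}$. Derivatives $L\partial_z$ are estimated in the same way, and time derivatives by the equations. So $\cL_e^{-1}$ multiplies sizes by $T$.

Let $\mathcal Q(V)=\cE(U_0+V)-\cE(U_0)-\cL_eV$. Each of its terms is at least quadratic or contains a $z$-derivative, since $Y-Y_x=a^{-1}YY_x\partial_z^2$. Define $V^{(0)}=0$ and $V^{(i+1)}=-\cL_e^{-1}(\cE(U_0)+\mathcal Q(V^{(i)}))$. The iterates have size $T\eps^2/L\le\eps^{5/2}$. Each step multiplies the size of their differences, and of the residual, by $T(L^{-1}+\eps^{5/2})\lesssim\eps^{1/2}$. Finitely many steps suffice.
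\end{proof}

\subsection{Formation of a thin jet}

Let $S\in C_c^\infty(-1,1)$ be the profile of Lemma \ref{app}, and let $\chi_M(r)=\chi(4M(r-1))$. The \emph{layer} is the set $\{|r-1|\le1/8,\ |z|\le1/\lambda\}$. We write $\partial_\lambda$ for any of $\partial_t,\partial_x,\lambda^{-1}\partial_z$.

\begin{lemma}\label{jet}
There is $V_J=(v,\alpha,\beta,(\ell_1,0))$ on $[-T,0]\times\R^3$, vanishing near $t=-T$, with $\|\cE(U_c+V_J)\|_{H^n}\le\eps^n$. It is negligible in every $H^k$ on $\{|z|\ge L/4\}$. With $\pi=\alpha+\beta$, the following bounds hold, and remain true after any number of derivatives $\partial_\lambda$:
\begin{equation}\label{jetb}
\begin{gathered}
(v,\alpha,\beta,N\ell_1,\nabla^2\pi)=O(\delta),\qquad (v_z,\pi)=O(\delta/\lambda),\\
\big(v_r-\delta e^{Nt}\chi_M(r)S(\lambda z),\ \beta\big)=O(\eps\delta),\qquad
V_J=O(\eps^2\lambda^{-1/2})\ \text{ outside the layer}.
\end{gathered}
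\end{equation}
\end{lemma}

\begin{proof}
We use $N\ell_1$ as the last unknown and multiply the last equation by $N$. Let a hat denote the Fourier transform in $z$, with dual variable $k$. We now say that $f$ has size $A$ if, for all $i,j$,
\[
\|\partial_t^i\hat f(t,\cdot,k)\|_{H^j(\R^2)}\lesssim Ae^{Nt}\lambda^{-1}\la k/\lambda\ra^{-j},\qquad
|\partial_\lambda^jf|\lesssim Ae^{Nt}\lambda^{-1/2}\ \text{ outside the layer}.
\]
Sizes multiply under products. If $f$ and $\partial_zf$ both satisfy the first bound, then
\begin{equation}\label{gain}
\int\la k/\lambda\ra^j\|\partial_t^i\hat f\|_{H^j}\,dk\lesssim Ae^{Nt}\lambda^{-1},
\end{equation}
because $\int\la k\ra^{-1}\la k/\lambda\ra^{-1}dk\le C\ln\lambda$. This applies to $Yf$ whenever $f$ has size $A$. We call $V$ \emph{good of size $A$} if $V$, $\partial_zv_z$ and $\partial_z\pi$ have size $A$.

The linearization $\cL_cV=f$ at $U_c$ reads
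\begin{equation}\label{Lc}
\begin{aligned}
\partial_tv+\nabla\pi+\beta\nabla P_c-\Phi\ell_1e_r&=f_1,&
\partial_t\alpha+v\cdot\nabla P_c+\dv v&=f_2,\\
c_v\partial_t\beta+\dv v+4e^{-P_c}B\beta&=f_3,&
N(\partial_t\ell_1+\ell_0'v_r)&=f_4 .
\end{aligned}
\end{equation}
We claim that if $f$ has size $A$ and vanishes near $t=-T$, then the solution with zero data is good of size $TA$.

By \eqref{Phi}, $|\Phi-N^2\ell_0'|\le2N^2$. Hence, for each $k$, the norm given by the energy density $|v|^2+|\alpha|^2+c_v|\beta|^2+|N\ell_1|^2$ grows at most at the rate $N+C\eps^2$. The system commutes with $\partial_t$. Commutators with $\partial_x^j$ contain only derivatives of lower order, with coefficients $O(N)$, and $NT\lesssim1$. Duhamel's formula and induction give the first bound for $V$. The equations then give it for $\partial_z\pi$ and $\partial_zv_z$. Thus \eqref{gain} applies to $v_z$, $\pi$ and $Y\beta$.

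Subtracting the second equation of \eqref{Lc} from the third gives
\[
c_p\partial_t\beta-v\cdot\nabla P_c+4be^{-P_c}\beta=f_3-f_2+\partial_t\pi+4be^{-P_c}Y\beta .
\]
At each point, $(v_r,\beta,N\ell_1)$ therefore solves a system of ordinary differential equations whose growth rate is again at most $N+C\eps^2$. Outside the layer its forcing is $O(Ae^{Nt}\lambda^{-1/2})$, since $T/\lambda\le\lambda^{-1/2}$. This proves the claim.

Put $S_\lambda(z)=S(\lambda z)-\lambda^{-1/2}S(\lambda^{1/2}z)$, which has mean zero. Define $V^0$ by
\[
v_r=-N\ell_1=\delta e^{Nt}\chi_MS_\lambda,\qquad
v_z=-\delta e^{Nt}\frac{(r\chi_M)'}r\int_{-\infty}^zS_\lambda,\qquad \alpha=\beta=0 .
\]
It is good of size $\delta$, and $v_z$ has size $\delta\lambda^{-1/2}$. By \eqref{Phi},
\[
\cL_cV^0=(Nv_ze_z,\ v\cdot\nabla P_c,\ 0,\ 0),
\]
which has size $\eps^2\delta$.

Let $\mathcal Q$ be a Taylor polynomial of high degree of $\cE(U_c+V)-\cL_cV$. Its only terms with $z$-derivatives are $v_z\partial_zV=(\lambda v_z)\lambda^{-1}\partial_zV$ and powers of $\beta$ times $\partial_z\pi$. The terms of degree $j$ coming from $F$ have coefficients $O(\eps^{2-j})$. Suppose that $V,V'$ are good of size $\delta$ and that $V-V'$ is good of size $A$. Then, by \eqref{gain}, $\mathcal Q(V)-\mathcal Q(V')$ has size $\delta A$.

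With $\chi_T=1-\chi(t+T)$, iterate
\[
V^{(0)}=\chi_TV^0,\qquad V^{(i+1)}=\chi_TV^0-\cL_c^{-1}\big(\chi_T\cL_cV^0+\mathcal Q(V^{(i)})\big).
\]
Each $V^{(i)}-\chi_TV^0$ is good of size $\eps\delta$, and each step gains the factor $T\delta\le\eps^2$. The error containing $\chi_T'$ is negligible, because $e^{-NT}$ is. For large $i$ and large Taylor degree, the residual and all its derivatives $\partial_\lambda$ are thus bounded in $L^2\cap L^\infty$ by any prescribed power of $\eps$.

This proves \eqref{jetb} except for $\partial_z^2\pi$. That bound follows by differentiating $e^\beta\partial_z\pi=-Dv_z+\text{residual}$, since $Dv_z=O(\delta/\lambda)$. Finally, $Y$ is bounded for the weight $e^{\sqrt a\la z\ra/2}$. The ordinary energy estimate with this weight bounds each iterate in weighted $H^k$ by $\lambda^Ce^{CT}$, with $C$ depending on $i,k$. As $T/L\le\eps^{1/2}$, the iterates are negligible for $|z|\ge L/4$.
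\end{proof}

Set $\bar U=U_0+V_e+V_J$. The function $U_0+V_e-U_c$ is negligible for $|z|\le2L/3$, and $V_J$ is negligible for $|z|\ge L/4$. Hence $\|\cE(\bar U)\|_{H^n}\le3\eps^n$.

\subsection{Instability of the jet}\label{s:KH}

We introduce the fast variables and a length:
\[
\tau=\lambda t,\qquad X'=\lambda X,\qquad y=\lambda(r-1),\qquad \zeta=\lambda z,\qquad R=\lambda^{9/10}.
\]
In these variables the radiation term, the force $F$ and the curvature terms carry a factor $\lambda^{-1}$.

To \emph{freeze $\bar U$ at a radius $\bar r$} means to evaluate $\delta^{-1}v_r$, $\beta$ and $\ell_1$ from $V_J$ at $t=0$, $r=\bar r$, and to multiply them by $\chi(\zeta)$. This gives profiles $\bar S,\bar\beta,\bar\ell$ which, by \eqref{jetb}, satisfy the assumptions of Lemma \ref{app} with $\vartheta=\chi_M(\bar r)$. The \emph{frozen system} is the linearization of the planar Euler equations at the corresponding parallel flow of constant pressure. With $\bar D=\partial_\tau+\delta\bar S\partial_y$ and $\bar\theta=e^{\bar\beta}$, it consists of
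\begin{equation}\label{frozen}
\bar Dv_r+\delta\bar S'v_z+\bar\theta\partial_y\pi=f_1,\qquad
\bar Dv_z+\bar\theta\partial_\zeta\pi=f_2,\qquad
\gamma^{-1}\bar D\pi+\partial_yv_r+\partial_\zeta v_z=f_3,
\end{equation}
and
\begin{equation}\label{frozen2}
\bar D(\beta-\pi/c_p)+\bar\beta'v_z=f_4,\qquad \bar D\ell+(\bar\ell'v_z,0)=f_5 .
\end{equation}
For $\bar r=1$, Lemma \ref{app} and \eqref{frozen2} provide a homogeneous solution $e^{\delta\sigma\tau+ik_*y}\hat V(\zeta)$, with $\operatorname{Re}\sigma\to\sigma_*>0$. Put
\[
V^1=\eta\big(1-\chi(\tau-\tau_0)\big)\chi(y/R)\operatorname{Re}\big(e^{\delta\sigma\tau+ik_*y}\hat V\big)
\quad\text{for }\tau\ge\tau_0:=-C_n\delta^{-1}|\ln\eps| ,
\]
and $V^1=0$ for $\tau\le\tau_0$. Here $C_n$ is a large constant.

In this subsection a function has size $A$ if it vanishes for $\tau\le\tau_0$ and is $O(Ae^{\delta\sigma_*\tau}\la X\ra^{-2})$ for $\tau\le0$, together with all its derivatives $\partial_\tau,\partial_{x'},\delta\partial_\zeta$. Thus $V^1$ has size $\eta/\delta$.

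\begin{lemma}\label{KH}
There is $V_K$ such that $V_K-V^1$ has size $\delta^{-C}\eta^2$ and $U^a:=\bar U+V_K$ satisfies $\|\cE(U^a)\|_{H^n}\le4\eps^n$. The exponent $C$ does not depend on $n$.
\end{lemma}

\begin{proof}
Let $\cL=\lambda^{-1}\cE'(\bar U)$. We construct a linear map $\mathcal T$ such that, if $f$ has size $A$, then $\mathcal Tf$ has size $\delta^{-C}A$ and $\cL\mathcal Tf-f$ has size $\lambda^{-1/2}\delta^{-C}A$.

Let $\Sigma=\{|r-1|\le1/8,\ z=0\}$. By a partition of unity, split $f$ into an outer part supported in $\{\operatorname{dist}(X,\Sigma)\ge1/16\}$ and inner parts. Each inner part is supported in $\{\operatorname{dist}(X,\Sigma)\le1/8\}$ and in an interval $|r-\bar r|\le\lambda^{-1/2}$, and these intervals have bounded overlap. For an inner part, we solve the system frozen at $\bar r$. For the outer part, we solve the system given by the principal part of $\cL$. The data at $\tau_0$ are zero, and $\mathcal Tf$ is the sum of the solutions.

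These systems are local and symmetric hyperbolic, so supports spread by at most $C|\tau_0|\lesssim\delta^{-1}$ in the fast variables. In particular, to estimate a solution at a point we may cut off the forcing outside a ball of that radius. For the outer part the derivatives of the coefficients are $O(\lambda^{-1/2})$, and ordinary energy estimates apply.

For an inner part, use Lemma \ref{app}(i), with the forcing smoothly extended and cut off beyond $\tau=0$. Since $\nu>0$ is arbitrary there, the loss $e^{\nu\delta|\tau_0|}$ is absorbed in the symbol $\lesssim$. This bounds all $(\tau,y)$-derivatives of $(v,\pi)$ in weighted $L^2$ by $\delta^{-C}A$. The last two equations of \eqref{frozen} express $\partial_\zeta\pi$ and $\partial_\zeta v_z$ through such derivatives. The first is a transport equation for $v_r$, whose integration costs $\delta^{-1}$. By induction on $j$, the derivatives $\partial_\zeta^j$ are thus bounded by $\delta^{-j}\delta^{-C}A$. Integrating \eqref{frozen2} and applying Sobolev's inequality cost a further fixed power of $\delta$.

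On the support of each solution, the coefficients we used differ from those of $\cL$ by $O(\lambda^{-1/2})$, by \eqref{jetb}. The nonlocal term carries the factor $\lambda^{-1}$. So $\mathcal T$ has the stated properties.

Write $\cL V^1=f^0+f^1$, where $f^0$ contains the derivative of the time cutoff. For large $C_n$ we have $\|\lambda f^0\|_{H^n}\le\eps^n/2$. The rest $f^1$ has size $\lambda^{-1/10}\delta^{-C}\eta$. Starting from $V=V^1$, repeatedly replace $V$ by $V-\mathcal Tf$, where
\[
f=\lambda^{-1}\big(\cE(\bar U+V)-\cE(\bar U)\big)-f^0 .
\]
Initially $f$ has size $\delta^{-C}\eta^2$. Each step multiplies this size by $\delta^{-C}(\lambda^{-1/2}+\eta)\le\eps$. Finitely many steps prove the lemma.
\end{proof}

\subsection{Solvability of the linearized system}\label{s:lin}

We return to the original variables. Let $I=[-T,t_1]$, where $t_1\in[-1,0]$. For $\Theta\ge1$ put
\[
[f]_{j,\Theta}=\|f\|_{L^2(I\times\R^3)}+\Theta^{-j}\|f\|_{H^j(I\times\R^3)} .
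\]
No initial condition is imposed in the next lemma.

\begin{lemma}\label{solv}
There is an absolute integer $d\ge4$ with the following property. For each $m>2d$ there is $N_1\ge10$, independent of $n$, such that, if $\eps$ is small, $\Theta\ge\lambda^{N_1}$, and $U=\bar U+W$ with
\begin{equation}\label{Wsmall}
\|W\|_{H^d(I\times\R^3)}+\Theta^{-m}\|W\|_{H^{m+d}(I\times\R^3)}\le\lambda^{-N_1},
\end{equation}
then for every $f\in H^m$ there are $V$ and a vector field $\xi$ satisfying
\begin{equation}\label{lin}
\cE'(U)V+\xi\cdot\nabla\cE(U)=f\ \text{ on }I\times\R^3,\qquad [(V,\xi)]_{m-d,\Theta}\le\Theta^d[f]_{m,\Theta}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Adapted norms.} Let $\varphi(z)=\lambda^{-\chi(3z/L)}$, and let $\partial_*$ stand for $\partial_t,\partial_x,\varphi\partial_z$. Extend $U-U_0$ and $f$ to all times by a Sobolev extension operator in $t$. By Lemmas \ref{ends} and \ref{jet}, with $h=e^{4\beta}-1$,
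\begin{equation}\label{coef}
\begin{gathered}
v,\quad v_z/\varphi,\quad \dv v,\quad \beta,\quad Yh,\quad \nabla Yh,\quad \nabla^j(P-P_0)\ (j\le2)\quad\text{are }O(\eps^{5/2}),\\
\ell-(\ell_0,\chi_L)=O(\eps^2).
\end{gathered}
\end{equation}
For $W=0$ these bounds hold after any number of derivatives $\partial_*$. Under \eqref{Wsmall}, with $N_1$ large, they hold after $d-6$ derivatives $\partial_*$ and $m$ further derivatives $\Theta^{-1}\partial_*$. Differentiating $\nabla_xP_0=F(x,(\ell_0,\chi_L))$, we also find
\begin{equation}\label{K}
\nabla^2P-e^{-\beta}\partial_XF=K+O(\eps^{5/2}),\qquad K:=\chi_L^2\Phi\,e_r\otimes e_r\le C\eps^2 .
\end{equation}

Let $\tilde z=\int_0^z\varphi^{-1}$. The map $f\mapsto\varphi^{1/2}f$ is unitary from $L^2(dt\,dx\,dz)$ to $L^2(dt\,dx\,d\tilde z)$. Through it we define Fourier multipliers in $(t,x,\tilde z)$, with dual variables $(\omega,k)\in\R\times\R^3$. For integers $|\mu|\le m$ set
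\[
\Lambda=\la(\omega,k)/\Theta\ra^\mu,\qquad \|f\|_\mu=\|\Lambda f\|,\qquad
Q_{\rm s}=\chi\Big(\frac{M^3\omega}{\la k/M^3\ra}\Big)\Lambda,\qquad Q_{\rm f}=\Lambda-Q_{\rm s}.
\]
The subscripts stand for slow and fast. Each derivative of these symbols gains $\la\omega,k\ra^{-1}$, up to a power of $M$, uniformly in $\Theta$.

Let $Q$ be any of the three multipliers. By the usual commutator estimates \cite[Ch.~18]{Hor}, the commutator of $Q$ with a first-order differential operator is bounded from $\|\cdot\|_\mu$ to $L^2$ in terms of the derivatives of the coefficients. The same holds for double commutators. By Peetre's inequality for $\Lambda$, these estimates use an absolute number of derivatives $\partial_*$ and $|\mu|$ further derivatives $\Theta^{-1}\partial_*$. This determines $d$.

In the new coordinates $\partial_z$ becomes $\varphi^{-1}\partial_{\tilde z}+\frac12\partial_{\tilde z}(\varphi^{-1})$. Its leading coefficient is large, but $\partial_{\tilde z}(\varphi^{-1})=-\varphi'/\varphi=O(\eps^{3/2})$. As operators from $\|\cdot\|_\mu$ to $L^2$, we thus have
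\begin{equation}\label{comm}
\begin{gathered}
[Q,D],\quad [D,[Q,D]],\quad [Q,e^{-\beta}]D,\quad [D,[Q,\nabla]]\quad\text{are }O(\eps^{5/2}),\\
[Q,\nabla],\ [Q,B]\ \text{ are }O(\eps^{3/2}),\qquad \|[Q,K]\|\le C\eps^2/M .
\end{gathered}
\end{equation}
For the last bound, note that $K$ does not depend on $t$, that each $k$-derivative of the symbol gains $M^{-3}$, and use \eqref{Phi}. For $[Q,B]$ we used $[Q,Y]=a^{-1}Y[Q,\partial_z^2]Y$ and the boundedness of $\nabla^jY$, $j\le2$, for $\|\cdot\|_\mu$. That boundedness follows by commuting with $\partial_*$, since $[\varphi\partial_z,\partial_z]=-\varphi'\partial_z$, and by duality. It also shows that $[D,Y]$ and $[D,\nabla Y]$ are $O(\eps^{5/2})$, if one writes $v\cdot\nabla f=\dv(vf)-f\dv v$.

Let $f$ be supported in $|t|\le2T$. Pairing $D\Lambda f$ with $t\Lambda f$ gives the first of the bounds
\begin{equation}\label{poin}
\|f\|_\mu\le CT\|Df\|_\mu,\qquad \|Qf\|_{L^2(|t|\ge4T)}\lesssim\eps\|f\|_\mu .
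\end{equation}
Commuting $Q$ with $\chi(t/2T)$ gives the second.

\emph{Step 2. The Lagrangian form.} The first bound in \eqref{poin} also holds for $D^*=-D-\dv v$. By duality we can solve $Dh_2=f_2$ and $Dh_4=f_4$ on $|t|<2T$, with loss $CT$ in $\|\cdot\|_m$. We look for $V=(v',\alpha',\beta',\ell')$ in terms of $\Xi=(\xi,\xi_4)$ and $\pi$:
\begin{equation}\label{ansatz}
v'=D\xi-\xi\cdot\nabla v,\qquad \alpha'+\beta'=\pi,\qquad \beta'=D\xi_4-\xi\cdot\nabla\beta,\qquad \ell'=h_4-\xi\cdot\nabla\ell .
\end{equation}
For a quantity $g$ with first variation $g'$, write $g^\sharp=g'+\xi\cdot\nabla g$. Then $(Dg)^\sharp=Dg^\sharp$ and $(\dv v)^\sharp=D\dv\xi$. The equation in \eqref{lin} is $\cE^\sharp=f$, and it follows from
\begin{align*}
e^{-\beta}D^2\xi+\nabla\pi+(\nabla^2P-e^{-\beta}\partial_XF)\xi+\nabla P\,D\xi_4&=e^{-\beta}(f_1+F_\ell h_4),\\
c_pD^2\xi_4-D\pi-D(\xi\cdot\nabla P)+(e^{-P}Bh)^\sharp&=f_3-f_2,\\
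-\dv\xi+D\xi_4-\pi-\xi\cdot\nabla P&=-h_2 .
\end{align*}
Here
\[
e^P(e^{-P}Bh)^\sharp=4B(e^{4\beta}D\xi_4)-(\pi+\xi\cdot\nabla P)Bh-b\,\xi\cdot\nabla Yh+b\dv Y(h\xi)-bY(h\dv\xi),
\]
and we eliminate $\dv\xi$ from this expression by the third equation.

Put $\mathcal A=\operatorname{diag}(e^{-\beta},e^{-\beta},e^{-\beta},c_p)$ and $K\Xi=(K\xi,0)$. The system takes the form, with the upper sign,
\begin{equation}\label{model}
\begin{aligned}
\mathcal AD^2\Xi+(\nabla\pi,-D\pi)+K\Xi\pm4(0,BD\xi_4)+\cR_1D\Xi+\cR_2\pi+\cR_3\Xi&=\tilde f,\\
-\dv\xi+D\xi_4-\pi+\cR_4\Xi&=g .
\end{aligned}
\end{equation}
By Step 1, for all the norms $\|\cdot\|_\mu$, the operators $\cR_i$ are $O(\eps^2)$, while $\cR_3$ and $[D,\cR_i]$ are $O(\eps^{5/2})$. The adjoint system has the same form with the lower sign.

Consider the lower sign, with $\Xi,\pi$ smooth and compactly supported in $\{|t|<2T\}$. We shall prove
\begin{equation}\label{apriori}
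\|(D\Xi,\pi)\|_\mu\le\eps^{-3}\big(\|\tilde f\|_\mu+\|g\|_\mu+\|Dg\|_\mu\big).
\end{equation}
Suppose on the contrary that the left side equals $1$ and the bracket is at most $\eps^3$. Then $\|\Xi\|_\mu\le CT$. For $i={\rm s},{\rm f}$, put $(\Xi_i,\pi_i)=Q_i(\Xi,\pi)$. By \eqref{comm} and $\eps T\to0$, this pair solves \eqref{model} without the terms $\cR_j$, with right sides $\tilde f_i,g_i$, and
\begin{equation}\label{err}
\|\tilde f_i\|+\|Dg_i\|=o(1/T),\qquad \|g_i\|\lesssim\eps^{1/2},\qquad \|D\Xi_i-Q_iD\Xi\|\lesssim\eps^{3/2}.
\end{equation}
We reach a contradiction by showing that $\|(D\Xi_i,\pi_i)\|=o(1)$ for both values of $i$.

\emph{Step 3. The fast part.} If the spectrum of a function $f$ lies in $\{4M^3|\omega|\ge\la k/M^3\ra\}$, then
\begin{equation}\label{ell}
\|f\|+\|\partial_*f\|\le CM^6\|\partial_tf\|,\qquad \|Df-\partial_tf\|\lesssim\eps^{5/2}\|\partial_tf\| .
\end{equation}
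Let $w(t)=w_0(t/T)$. Here $w_0\ge1$ is bounded, and $w_0'\ge0$ is a Schwartz function, positive on $[-4,4]$, with compactly supported Fourier transform.

We drop the subscript ${\rm f}$ and pair the first equation with $w\partial_t\Xi$. Up to errors $O(\eps^{5/2})$, which are controlled by \eqref{coef} and \eqref{ell}, integration by parts gives
\begin{align*}
\la\mathcal AD^2\Xi,w\partial_t\Xi\ra&=-\frac12\int w'\big(|\partial_t\xi|^2+c_p|\partial_t\xi_4|^2\big),\\
\la(\nabla\pi,-D\pi),w\partial_t\Xi\ra&=\la w\pi,\partial_t(\pi+g)\ra+\int w'\pi\,\partial_t\xi_4 .
\end{align*}
Hence
\begin{multline}\label{energy}
\frac12\int w'\big(|\partial_t\xi|^2+c_v|\partial_t\xi_4|^2+|\pi-\partial_t\xi_4|^2\big)+4\la B\partial_t\xi_4,w\partial_t\xi_4\ra\\
=\la K\Xi-\tilde f,w\partial_t\Xi\ra+\la w\pi,\partial_tg\ra+O(\eps^{5/2}).
\end{multline}
We have $B\ge0$, and $\|K\Xi\|\lesssim\eps^2$ by \eqref{ell}. Let $\tilde Q=1-\chi(4M^3\omega/\la k/M^3\ra)$. This multiplier equals $1$ on the spectrum of $w\pi$, so we may replace $g$ by $\tilde Qg$. By \eqref{ell} and \eqref{err},
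\[
\|\partial_t\tilde Qg\|\le2\|D\tilde Qg\|=o(1/T).
\]
The right side of \eqref{energy} is therefore $o(1/T)$. Since $w'\ge c_0/T$ for $|t|\le4T$, and \eqref{poin} controls the remaining times, $\|(D\Xi_{\rm f},\pi_{\rm f})\|=o(1)$.

\emph{Step 4. The slow part.} Pair the first equation for the slow part with $\Xi_{\rm s}$. The symmetric part of $BD$ is $O(\eps^{5/2})$, so it contributes $O(\eps^{5/2}T^2)=o(1)$. Using the second equation and the one-sided bound \eqref{K}, we obtain
\begin{equation}\label{virial}
\la\mathcal AD\Xi_{\rm s},D\Xi_{\rm s}\ra=\|\pi_{\rm s}\|^2+\la K\Xi_{\rm s},\Xi_{\rm s}\ra+o(1)\le\|\pi_{\rm s}\|^2+C\eps^2T^2+o(1).
\end{equation}
It remains to show that $\|\pi_{\rm s}\|=o(1)$. Let $\Pi$ be the projection onto frequencies at most $M^{-2}$ in the ordinary variable $X$.

On the support of the symbol of $Q_{\rm s}$ we have $|\omega|\le2M^{-3}\la k\ra$. Since $\varphi\le1$, the multiplier $\la k\ra$ maps $L^2$ into the ordinary space $L^2_tH^{-1}_X$. Thus
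\[
\|\partial_tQ_{\rm s}D\xi\|_{L^2H^{-1}}\le CM^{-3}.
\]
By \eqref{coef} and \eqref{comm}, $e^{-\beta}D^2\xi_{\rm s}$ differs from $\partial_tQ_{\rm s}D\xi$ by $O(\eps^{3/2})$ in this norm. Also $\|K\xi_{\rm s}\|\lesssim\eps$. The equation now gives
\[
\|(1-\Pi)\pi_{\rm s}\|\le CM^2\|\nabla\pi_{\rm s}\|_{L^2H^{-1}}=o(1).
\]

For the low frequencies, note that $K$ is supported in $r\le2$. Bernstein's inequality in $x$ gives
\[
\|\Pi K\Xi_{\rm s}\|\le CM^{-2}\cdot\eps^2M\cdot T=o(1/T).
\]
A differential operator in $\partial_*$ with coefficients $O(\eps^{5/2})$ has norm $O(\eps^{5/2})$ when placed between $\Pi$ and $Q_{\rm s}$. Indeed, time derivatives of $Q_{\rm s}$ are controlled by spatial ones, and these can be moved onto $\Pi$.

Consequently $\Pi(\Xi_{\rm s},\pi_{\rm s})$ solves \eqref{model} with $D=\partial_t$, $\beta=0$, $K=0$ and $\cR_j=0$. Its right sides satisfy $\|\tilde f\|+\|\partial_tg\|=o(1/T)$, and $\|\partial_t\Pi\Xi_{\rm s}\|\le C$. For this system \eqref{energy} is an exact identity. Together with \eqref{poin}, it gives $\|\Pi\pi_{\rm s}\|=o(1)$. In view of \eqref{virial}, this proves \eqref{apriori}.

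\emph{Step 5. Duality.} Take $\mu=-m$. By \eqref{poin} and \eqref{apriori}, the adjoint system satisfies
\[
\|(\Xi,\pi)\|_{-m}\le C\eps^{-4}\Theta\|(\tilde f,g)\|_{1-m}.
\]
The Hahn--Banach theorem gives a solution of the original system on $|t|<2T$ with
\[
\|(\Xi,\pi)\|_{m-1}\le C\eps^{-4}\Theta\|(\tilde f,g)\|_m .
\]
Averaging over the orthogonal group makes it equivariant. Define $V$ by \eqref{ansatz}. The adapted and the ordinary norms are equivalent up to factors $\lambda^{Cm}$, which are at most $\Theta$ if $N_1$ is large. This gives \eqref{lin}.
\end{proof}

\subsection{The exact solution}\label{s:exact}

We now prove Lemma \ref{key}(i). Let $J=4d+s+20$ and $m=4J$, and take $N_1$ from Lemma \ref{solv}. By Lemma \ref{KH} we can choose $C_1$, independent of $n$, so that the time
\[
\tau_1=\lambda t_1=-C_1\delta^{-1}|\ln\eps|
\]
satisfies
\begin{equation}\label{t1}
e^{\delta\sigma_*\tau_1}\le\lambda^{-1},\qquad \|V_K\|_{H^{m+d}(I\times\R^3)}\le\tfrac14\lambda^{-N_1}.
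\end{equation}

On $I$ we use a Nash--Moser iteration with an approximate inverse, as in \cite{Zeh}. Let $\Theta_0=\lambda^{N_2}$ with $N_2\ge2N_1$, and $\Theta_{i+1}=\Theta_i^{3/2}$. We construct $U^{(i)}=\bar U+W^{(i)}$ satisfying \eqref{Wsmall} with $\Theta=\Theta_i$, and
\begin{equation}\label{NM}
[\cE(U^{(i)})]_{m,\Theta_i}\le\Theta_i^{-J}.
\end{equation}
If $n$ is large in terms of $N_2$, we can take $U^{(0)}=U^a$.

Given $U^{(i)}$, write $\Theta=\Theta_i$ and solve \eqref{lin} with $f=-\cE(U^{(i)})$. Put $U^{(i+1)}=U^{(i)}+\mathcal SV$, where $\mathcal S$ is an equivariant smoothing operator at frequency $\Theta_{i+1}$. Then
\begin{gather*}
\|(V,\xi)\|_{H^j}\le C\Theta^{j+d-J}\quad(j\le m-d),\qquad \|\mathcal SV\|_{H^{m+d}}\le C\Theta^{m+3d-J},\\
\|(1-\mathcal S)V\|_{H^1}\le C\Theta^{\frac32(1+d-m)+m-J}\le C\Theta^{-2J}.
\end{gather*}
Summing the increments gives $\|W^{(i+1)}\|_{H^{m+d}}\le\Theta^m$, and \eqref{Wsmall} at the next step.

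The new residual equals
\[
-\xi\cdot\nabla\cE(U^{(i)})-\cE'(U^{(i)})(1-\mathcal S)V
\]
plus a remainder which is quadratic in $\mathcal SV$. Its $L^2$ norm is therefore at most $C\Theta^{2d+7-2J}$. By Moser's inequalities its $H^m$ norm is at most $\Theta^{m+1}$. Since
\[
C\Theta^{2d+7-2J}+\Theta^{1-m/2}\le\Theta^{-3J/2},
\]
we recover \eqref{NM}. The iterates converge to a solution $U$ with $\|U-U^a\|_{H^{s+1}(I\times\R^3)}\le\Theta_0^{-1}$. Note that $U^a(-T)=U_0$.

On $[t_1,0]$ we solve the initial value problem, in the fast variables and with $\ell$ replaced by $\delta\ell$. By \eqref{jetb} and Lemma \ref{KH}, the derivatives of $U^a$ of orders $1$ to $6$ are then at most $C\delta$. The constant $C$ is determined by $S$ and does not depend on $n$. The zero-order terms have coefficients $O(\delta^{-C}\lambda^{-1})$.

The $H^5$ energy estimate for $U-U^a$ thus has growth factor $e^{C\delta|\tau_1|}=\eps^{-CC_1}$, as long as this difference is at most $\delta$. Choosing $N_2$ large, and then $n$, we obtain Lemma \ref{key}(i).

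\subsection{Estimates ahead of the acoustic front}\label{s:front}

From now on we work in the fast variables, and we write $X$ and $\nabla$ for $X'$ and $\nabla_{X'}$. Put
\[
Z=\delta^{-2},\qquad T_1=\eta^{-3},\qquad T_2=10cT_1,\qquad \fd(X)=\operatorname{dist}(X,\lambda\Sigma).
\]
Let $\bU=(\bu,\alpha,\beta)$ be a solution as in Lemma \ref{key}(ii). We suppose, for a contradiction, that it exists up to $\tau=T_1$; note that $T_1<\lambda$. We write $f\preceq g$ for $|f|\le T_1^Cg$. The exponents $C$ that occur are absolute, and $k_1$ is so large that $T_1^C\le\lambda^{1/100}$.

Let $v$ be the meridional part of $\bu$. By \eqref{size1}, \eqref{jetb} and \eqref{t1}, at $\tau=\tau_1$ we have $|\bU|=o(1)$ everywhere, and
\begin{equation}\label{quiet}
\sum_{j=1}^3|\nabla^j\bU|\le\lambda^{-1/2}\quad(\fd\ge3),\qquad
|v|+|\beta|+|P-P_c|\le\lambda^{-1/2}\quad(3\le\fd\le\lambda).
\end{equation}

\begin{lemma}\label{front}
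For $\tau_1\le\tau\le T_1$ we have $|\bU(\tau)-\bU(\tau_1)|\le\lambda^{-1/5}$ on $\{\fd\ge c\tau+Z\}$. Moreover,
\begin{equation}\label{locen}
\sup_\tau\int_{\fd\le2T_2}\rho(1+|\bu|^2+\theta)\,dX+\lambda^{-1}\int_{\tau_1}^{T_1}\!\!\int_{\fd\le2T_2}\theta^4\,dX\,d\tau\le C\lambda^2T_1 .
\end{equation}
\end{lemma}

\begin{proof}
Define the radiated power and the position of the front by
\[
\fp(\tau)=\lambda^{-4}\int_{\fd\le T_2}\theta^4dX,\qquad
h(\tau)=3+\Big(c+\frac2{T_1}\Big)(\tau-\tau_1)+2\lambda^{1/2}\int_{\tau_1}^\tau\fp .
\]
By continuity, it suffices to improve strictly the following bounds, assumed on some interval starting at $\tau_1$:
\begin{equation}\label{boot}
\begin{gathered}
\int\fp\,d\tau\le\lambda^{-3/4},\\
|\bU-\bU(\tau_1)|\le\lambda^{-1/5},\qquad |\nabla\bU|\le\lambda^{-1/4}\min(1,\fd-h)^{-1/2}\qquad\text{on }\{\fd>h\}.
\end{gathered}
\end{equation}
They imply $h<\min(T_2,c\tau+Z)$.

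\emph{Step 1. The radiation field.} Write $E=Y\theta^4=E_1+E_2$, where $E_1=Y(1_{\fd\le h}\theta^4)$. By \eqref{boot}, $|E_2|+\lambda|\nabla E_2|\le C$.

The source of $E_1$ is axisymmetric and, in the original variables, lies in $1/2\le r\le2$. The mean of $|X-\cdot|^{-1-j}$ over a circle of such a radius is at most $Cl^{-j}$ for $j\ge1$, and $C\ln(2+1/l)$ for $j=0$. Here $l$ is the distance from $X$ to the circle. After rescaling we get, on $\{\fd>h\}$,
\begin{equation}\label{E1}
\lambda^{-1}E_1\le C\fp\ln\Big(2+\frac\lambda{\fd-h}\Big),\qquad \lambda^{-1}|\nabla E_1|\le\frac{C\fp}{\fd-h}.
\end{equation}

\emph{Step 2. Mass and energy.} Test the mass and energy equations with $\chi(\fd/T_2)$. Its support has volume at most $C\lambda^2T_1$, and its gradient is supported where $\bU$ is bounded. The energy source is $b\lambda^{-1}(E-\theta^4)$. In the original variables the integral of the kernel of $Y$ over a horizontal plane is bounded. Hence $Y\chi(\fd/T_2)\le CT_1/\lambda$, and
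\[
\int\chi(\fd/T_2)E\le C\lambda^2T_1+\frac{CT_1}\lambda\int\chi(\fd/T_2)\theta^4 .
\]
The last term is absorbed. This gives \eqref{locen} on the interval considered. In particular $\int\fp\le CT_1/\lambda$, which improves the first bound in \eqref{boot}.

\emph{Step 3. Backward cones.} The equations have the symmetrizable form
\begin{equation}\label{sys}
\partial_\tau\bU+\sum_jA^j\partial_j\bU=\lambda^{-1}(g_0+g_1E).
\end{equation}
In $\{\fd\le\lambda/2\}$ we use axisymmetry to write the convection by the swirl as a zero-order term. There $A^j,g_0,g_1$ are smooth functions of $(X/\lambda,\bU)$. By \eqref{quiet} and \eqref{boot}, where also $\fd>h$ the propagation speed $|v|+\sqrt{\gamma\theta}$ is less than $c+1/T_1$. Far from $\lambda\Sigma$ we keep the Cartesian form, whose speed is less than $2c$.

Fix $(\bar\tau,\bar X)$ with $\Delta:=\min(1,\fd(\bar X)-h(\bar\tau))>0$. For $\tau\le\bar\tau$ put
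\[
\varrho(\tau)=\frac\Delta2+\frac{\bar\tau-\tau}{T_1}+\lambda^{1/2}\int_\tau^{\bar\tau}\fp\ \le4 .
\]
Let $\mathcal B_\tau$ be the ball with center $\bar X$ and radius $\varrho+c(\bar\tau-\tau)$. If $\fd(\bar X)>\lambda/4$, replace $c$ by $2c$. These balls shrink faster than the propagation speed, and $\fd-h\ge\varrho$ on $\mathcal B_\tau$. Their radii lie between $\varrho$ and $CT_1\varrho$. Moreover,
\[
1\preceq|\varrho'|,\qquad \fp\le\lambda^{-1/2}|\varrho'| .
\]

By Step 1 and interior estimates for the equation $\lambda^2\dv\nabla E=a(E-\theta^4)$, on $\mathcal B_\tau$ we have
\begin{equation}\label{Eb}
\varrho^{1/2}|E|+\varrho|\nabla E|+\sum_{j=2}^3\varrho^{j-3/2}\|\nabla^jE\|_{L^2(\mathcal B_\tau)}\preceq\lambda^{1/2}|\varrho'| .
\end{equation}
It follows from \eqref{sys} that $|\partial_\tau\bU(\tau,\bar X)|\preceq\lambda^{-1/4}|\varrho'|\varrho^{-1/2}$. Integration in $\tau$ improves the second bound in \eqref{boot}.

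Let $e_j(\tau)$ be the $L^2(\mathcal B_\tau)$ norm of $\nabla^j\bU$, taken with the symmetrizer. Differentiate \eqref{sys} and use \eqref{boot}, \eqref{Eb} and
\[
\|\nabla^2\bU\|^2_{L^4(\mathcal B_\tau)}\le C\|\nabla\bU\|_{L^\infty(\mathcal B_\tau)}(e_3+\varrho^{-1}e_2).
\]
The boundary terms have the good sign, and we find the upper bounds
\begin{align*}
(e_1+e_2)'&\le T_1^C|\varrho'|\varrho^{-1/2}\big(\lambda^{-1/4}(e_1+e_2)+\lambda^{-1/2}\big),\\
e_3'&\le T_1^C|\varrho'|\big(\lambda^{-1/4}\varrho^{-1/2}e_3+\varrho^{-3/2}(e_2+\lambda^{-1/2})\big).
\end{align*}
By \eqref{quiet}, $e_j(\tau_1)\preceq\lambda^{-1/2}$. Gronwall's inequality, with $\varrho$ as the variable of integration, yields
\[
e_1+e_2\preceq\lambda^{-1/2},\qquad e_3(\bar\tau)\preceq\lambda^{-1/2}\Delta^{-1/2}.
\]

If $\Delta=1$, Sobolev's inequality gives $|\nabla\bU(\bar\tau,\bar X)|\preceq\lambda^{-1/2}$. In general, the oscillation of $\nabla\bU$ on $\mathcal B_{\bar\tau}$ is at most
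\[
C(\Delta^{-1/2}e_2+\Delta^{1/2}e_3)\preceq\lambda^{-1/2}\Delta^{-1/2}.
\]
Sum these oscillations over a chain of balls with geometrically growing radii, along the ray from $\bar X$ on which $\fd$ increases at unit rate. We obtain $|\nabla\bU(\bar\tau,\bar X)|\preceq\lambda^{-1/2}\Delta^{-1/2}$, which improves the last bound in \eqref{boot}.
\end{proof}

\subsection{The radiated wave and the blow-up}\label{s:blow}

Let $\la g\ra(\tau,\zeta)$ now denote the horizontal mean of $g$ with weight $\chi(2y/R)$. This weight has integral comparable to $\lambda R$, and $\fd=|\zeta|$ on its support. Put
\[
p_*=e^{P_c(1)},\qquad \hat\rho=\rho/p_*,\qquad \fn=(p/p_*)^{1/\gamma},\qquad \Psi(\xi)=\xi^\gamma-1-\gamma(\xi-1).
\]
Then
\begin{equation}\label{cons}
\begin{gathered}
\hat\rho_\tau+\dv(\hat\rho\bu)=0,\qquad (\hat\rho u_z)_\tau+\dv(\hat\rho u_z\bu)+\partial_\zeta\fn^\gamma=0,\\
\fn_\tau+\dv(\fn\bu)=\frac{b\,\fn\,(E-\theta^4)}{\lambda c_pp}.
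\end{gathered}
\end{equation}
We first show that the jet has emitted a compression wave by the time $\tau=0$.

\begin{lemma}\label{wave}
Let $\kappa=2\delta\operatorname{Re}\sigma/c$. At $\tau=0$ and for $\delta^{-1}\le\zeta\le2Z$,
\[
\la c(\fn-1)+\hat\rho u_z\ra\ge\frac\kappa{3c}\,\eta^2e^{-\kappa\zeta}-\delta^{-C}\eta^3 .
\]
\end{lemma}

\begin{proof}
Let $\bar\theta$ be the temperature profile frozen at $r=1$. Set
\[
\fa=\la\fn-1\ra,\qquad \fm=\la\hat\rho u_z\ra,\qquad G_1=\la(\bar\theta\hat\rho-\fn)u_z\ra,\qquad G_2=\la\hat\rho u_z^2+\Psi(\fn)\ra .
\]
For $\tau_1\le\tau\le0$ and $|\zeta|\le\lambda^{1/2}$, averaging \eqref{cons} gives
\begin{equation}\label{mean}
\fa_\tau+(\bar\theta\fm-G_1)_\zeta=0,\qquad \fm_\tau+(\gamma\fa+G_2)_\zeta=0,
\end{equation}
up to errors $O(1/R)$ in $C^1_\zeta$.

By Lemma \ref{KH} and \eqref{jetb},
\[
G_i=\eta^2e^{c\kappa\tau}G_i^*(\zeta)+O(\delta^{-C}\eta^3)\quad\text{in }C^2_\zeta,
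\]
where $G_i^*$ are the means of the terms quadratic in the growing mode. The linear part of $\bar\theta\hat\rho-\fn$ is $\pi/c_p-\beta$. By \eqref{frozen2} and $\bar\beta=O(\eps\delta)$, the function $G_1^*$ is thus $O(\eps)$ and supported in $[-2,2]$. By Lemma \ref{app}(ii),
\[
0\le G_2^*\le Ce^{-c_0|\zeta|},\qquad \int G_2^*\,d\zeta=\frac12+o(1).
\]

We look for a solution $e^{c\kappa\tau}(\fa^*,\fm^*)$ of \eqref{mean} with sources $e^{c\kappa\tau}G_i^*$. With $j=\bar\theta\fm^*-G_1^*$, the equations become
\[
\fa^*=-\frac{j'}{c\kappa},\qquad -j''+\kappa^2j=-\frac\kappa c(G_2^*)'-\kappa^2(\fm^*-j).
\]
Equivalently,
\[
j(\zeta)=\frac\kappa{2c}\int e^{-\kappa|\zeta-\zeta'|}\Big(\operatorname{sgn}(\zeta-\zeta')G_2^*-c(\fm^*-j)\Big)(\zeta')\,d\zeta' .
\]
The function $\fm^*-j=(\bar\theta^{-1}-1)j+\bar\theta^{-1}G_1^*$ is supported in $[-2,2]$. A contraction gives a solution with $|j|\le C\kappa$, and then $\fm^*-j=O(\eps)$. For $\zeta\ge\delta^{-1}$, both $\fm^*$ and $c\fa^*$ therefore equal
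\[
\frac\kappa{4c}(1+o(1))e^{-\kappa\zeta}.
\]

At $\tau_1$, both $(\fa,\fm)$ and $\eta^2e^{c\kappa\tau}(\fa^*,\fm^*)$ are $O(\lambda^{-1/10})$ in $C^1$, by \eqref{jetb} and \eqref{t1}. We apply the $H^1$ energy estimate for \eqref{mean} on backward cones of height $|\tau_1|\lesssim\delta^{-1}$; its growth rate is $O(\eps\delta)$. It bounds their difference at $\tau=0$ by $\delta^{-C}\eta^3$.
\end{proof}

We can now finish the proof of Lemma \ref{key}(ii). Split the density as
\[
\hat\rho=\rho_1+\rho_2,\qquad \rho_1=\min(\hat\rho,\fn),\qquad \rho_2=(\hat\rho-\fn)_+ .
\]
Thus $\rho_2$ measures the deficit of entropy. Where $\rho_2>0$ we have $\fn/p\le C/\theta$. Since $E\ge0$, \eqref{cons} gives
\begin{equation}\label{rho2}
\partial_\tau\rho_2+\dv(\rho_2\bu)\le C\lambda^{-1}\theta^3 .
\end{equation}

We record three bounds for $0\le\tau\le T_1$ and $|\zeta|\le2T_2$.
\begin{itemize}
\item By H\"older's inequality and \eqref{locen},
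\[
\lambda^{-1}\iint\la\theta^3\ra\,d\zeta\,d\tau\le\frac C{\lambda R}(\lambda^2T_1)^{3/4}(\lambda T_1^2)^{1/4}\preceq\lambda^{-3/20}.
\]
\item Average \eqref{rho2} and the first two equations of \eqref{cons}. By \eqref{locen}, the horizontal fluxes leave errors whose $L^1_\zeta$ norm is at most $C\lambda^2T_1/(\lambda R^2)\preceq\lambda^{-4/5}$.
\item For $|\zeta|\ge c\tau+Z$ and $|y|\le R$, the functions $\hat\rho-1$, $\fn-1$ and $u_z$ are $O(\lambda^{-1/10})$, by \eqref{quiet} and Lemma \ref{front}.
\end{itemize}

During $[\tau_1,0]$ particles move vertically by less than $1$ and radially by $O(1)$, and $\hat\rho/\fn$ changes along them at rate $O(1/\lambda)$. So at $\tau=0$ we have
\begin{equation}\label{ent0}
\hat\rho-\fn=O(\lambda^{-1/10})\qquad\text{for }4\le|\zeta|\le2T_2,\ |y|\le R .
\end{equation}
Testing the mean of \eqref{rho2} with $\chi(\zeta/T_2)$, we conclude that
\begin{equation}\label{mass2}
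\int_{|\zeta|\le T_2}\la\rho_2\ra\,d\zeta\le C,\qquad 0\le\tau\le T_1 .
\end{equation}

Define
\begin{align*}
\mathfrak r&=c(\hat\rho-1)+\hat\rho u_z-2c\rho_2=c(\rho_1-1)+\rho_1u_z+\rho_2(u_z-c),\\
\mathfrak g&=\rho_1u_z^2+\rho_2(u_z-c)^2+\Psi(\rho_1)+(\fn^\gamma-\rho_1^\gamma).
\end{align*}
Every term of $\mathfrak g$ is nonnegative. Because $c^2=\gamma$, the vertical flux of $\mathfrak r$ is
\[
c\hat\rho u_z+\hat\rho u_z^2+\fn^\gamma-1-2c\rho_2u_z=c\,\mathfrak r+\mathfrak g .
\]
Moreover $\Psi(\xi)\ge c_0\min(|\xi-1|,|\xi-1|^2)$. Young's inequality therefore gives
\begin{equation}\label{young}
\mathfrak r\le C\big(\varsigma^{-1}\mathfrak g+\varsigma(1+\rho_2)\big),\qquad 0<\varsigma\le1 .
\end{equation}

Let $\psi$ be the continuous function which vanishes outside $[\delta^{-1},2Z]$, has slope $1$ on $[\delta^{-1},Z]$, and is affine on $[Z,2Z]$. Put
\[
\mathfrak F(\tau)=\int\psi(\zeta-c\tau)\la\mathfrak r\ra\,d\zeta,\qquad
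\mathfrak G(\tau)=\int_{c\tau+1/\delta}^{c\tau+Z}\la\mathfrak g\ra\,d\zeta .
\]
By Lemma \ref{wave} and \eqref{ent0},
\[
\mathfrak F(0)\ge c_0\eta^2/\delta-\delta^{-C}\eta^3\ge\eta^2 .
\]
Integrate the balance law for $\mathfrak r$ against $\psi(\zeta-c\tau)$. By the three bounds above, the source, the horizontal fluxes and the region where $\psi'<0$ together cost at most $T_1^C\lambda^{-1/10}\le\eta^3$. Hence
\begin{equation}\label{F1}
\mathfrak F(\tau)\ge\frac{\eta^2}2+\int_0^\tau\mathfrak G .
\end{equation}
On the other hand, \eqref{mass2} and \eqref{young} with $\varsigma=\eta^2Z^{-3}$ give
\[
\mathfrak F\le CZ^4\eta^{-2}\mathfrak G+\frac{\eta^2}4 .
\]
Since $\mathfrak F\ge\eta^2/2$, it follows that $\mathfrak G\ge c_0\eta^2Z^{-4}\mathfrak F$. By \eqref{F1},
\[
\mathfrak F(T_1)\ge\frac{\eta^2}2\exp\big(c_0\eta^{-1}\delta^8\big)\ge\frac{\eta^2}2e^{c_0/\delta}.
\]
But \eqref{locen} bounds $\mathfrak F(T_1)$ by a fixed power of $1/\eps$. This is a contradiction for small $\eps$. Lemma \ref{key}, and with it Theorem \ref{main}, is proved. \qed

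\section{Appendix}

We prove here the facts about parallel flows used in Section \ref{s:KH}. They rest on the classical theory of Rayleigh's equation and on the identity behind Howard's semicircle theorem \cite{How}.

\begin{lemma}\label{app}
There are $S\in C_c^\infty(-1,1)$, $\sigma_*>0$, $k_*\ne0$ and an absolute integer $C_0$ with the following properties. Let $\vartheta\in[0,1]$. Let $\bar S,\bar\beta$ be supported in $[-2,2]$, and suppose that $\bar S-\vartheta S$ and $\bar\beta/\delta$ are $O(\eps)$ in every $C^j$.
\begin{itemize}
\item[(i)] For every $\nu>0$ and small $\eps$, the forward solution of \eqref{frozen} with smooth compactly supported forcing satisfies, in $L^2(d\tau\,dy\,d\zeta)$,
\[
\|e^{-\delta(\sigma_*+\nu)\tau}(v,\pi)\|\le C_\nu\delta^{-C_0}\sum_{j\le C_0}\|e^{-\delta(\sigma_*+\nu)\tau}\partial_{\tau,y}^jf\| .
\]
\item[(ii)] If $\vartheta=1$, the homogeneous system has a solution $e^{\delta\sigma\tau+ik_*y}(\hat v,\hat\pi)(\zeta)$ with
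\[
\operatorname{Re}\sigma=\sigma_*+o(1),\qquad |\sigma|\le C,\qquad \|\hat v_z\|=1,\qquad |\partial_\zeta^j(\hat v,\hat\pi/\delta)|\le C_je^{-c_0|\zeta|}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Replace $(\partial_\tau,\partial_y)$ by $(\delta\sigma,ik)$, where $\operatorname{Re}\sigma$ is bounded below by a positive constant. Put
\[
\Omega=\sigma+ik\bar S,\qquad v_z=\Omega\xi,\qquad \pi=\delta\varpi,\qquad \mathcal K=k^2\bar\theta+\delta^2\Omega^2/\gamma .
\]
Eliminating $v_r$, we obtain
\begin{equation}\label{ode}
\Omega^2\xi'+\mathcal K\varpi=g_1,\qquad \bar\theta\varpi'+\Omega^2\xi=g_2,\qquad |g_1|+|g_2|\le C\delta^{-1}\la\sigma,k\ra|f| .
\end{equation}
We distinguish two cases. Let $C_2=2\|S\|_{L^\infty}+1$.

Suppose first that $|\sigma|\ge C_2|k|$. From $\int(\varpi\bar\xi)'=0$ we get
\[
\left|\int\Omega^2\Big(\frac{|\xi|^2}{\bar\theta}+\frac{k^2\bar\theta|\varpi|^2}{|\Omega|^4}\Big)+\frac{\delta^2}\gamma\int|\varpi|^2\right|\le C\|g\|\,\|(\xi,\varpi)\| .
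\]
Multiply the expression inside the modulus by the complex conjugate $\bar\sigma$ and take real parts. Since
\[
\operatorname{Re}(\bar\sigma\Omega^2)=\operatorname{Re}\sigma\,(|\sigma|^2-k^2\bar S^2)\ge\tfrac12|\sigma|^2\operatorname{Re}\sigma,
\]
we find $\|(\xi,\varpi)\|\le C\delta^{-2}|\sigma|\,\|g\|$.

Suppose next that $|\sigma|\le C_2|k|$. Then $\mathcal K=k^2(1+O(\delta))$ and $\mathcal K'/\mathcal K=O(\delta)$. Eliminating $\varpi$ gives
\begin{equation}\label{ray}
v_z''-\frac{\mathcal K}{\bar\theta}v_z-\frac{\Omega''}\Omega v_z-\frac{\mathcal K'}{\mathcal K}\Big(v_z'-\frac{\Omega'}\Omega v_z\Big)=g_3,\qquad \|g_3\|_{H^{-1}}\le C\la k\ra^C\|g\| .
\end{equation}
Since $|\Omega'/\Omega|+|\Omega''/\Omega|\le C|k|$, this equation is coercive on $H^1$ for large $|k|$. The remaining pairs $(\sigma,k)$ form a compact set on which $k\neq0$. There the operator in \eqref{ray} is an $o(1)$ perturbation of
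\[
\mathcal H_\vartheta(\sigma,k)=\partial_\zeta^2-k^2-\frac{ik\vartheta S''}{\sigma+ik\vartheta S}\colon H^1\to H^{-1},
\]
which is Fredholm of index zero and holomorphic in $\sigma$.

Let $\sigma_*$ be the supremum of $\operatorname{Re}\sigma$ over the pairs with $\operatorname{Re}\sigma>0$ for which $\mathcal H_1(\sigma,k)$ has a kernel. We choose $S$ so that such a pair exists. For $k=1$, a kernel corresponds to a decaying solution of
\[
\xi'=-\varpi/\Omega^2,\qquad \varpi'=-\Omega^2\xi,\qquad \Omega=\sigma+iS .
\]
The Wronskian of the solutions decaying at $-\infty$ and at $+\infty$ is holomorphic in $\operatorname{Re}\sigma>0$, and it is nonzero for large $\sigma$. It is continuous under bounded almost everywhere convergence of profiles supported in $(-1,1)$. For $S=1_{(-1/2,1/2)}$ it vanishes when
\[
(\sigma+i)^2\tanh\tfrac12=-\sigma^2,
\]
and this equation has a root with positive real part. By Hurwitz's theorem, a mollification $S$ of this profile has $\sigma_*>0$.

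The two cases above, with $\delta=0$ and $g=0$, confine the pairs with a kernel and with $\operatorname{Re}\sigma\ge c_0$ to a compact set. So $\sigma_*$ is finite, and it is attained for some $k_*\neq0$.

By scaling $\sigma$, the operator $\mathcal H_\vartheta(\sigma,k)$ is invertible for $\operatorname{Re}\sigma>\sigma_*$, $k\ne0$ and $0\le\vartheta\le1$. Its inverse is uniformly bounded on compact sets. Altogether,
\[
\|(v,\pi)\|\le C_\nu\delta^{-C_0}\la\sigma,k\ra^{C_0}\|f\|\qquad\text{for }\operatorname{Re}\sigma\ge\sigma_*+\nu .
\]
For each $k$ the resolvent exists when $\operatorname{Re}\sigma$ is large. By this bound and connectedness, it exists in the whole half-plane. Shifting the contour in the Laplace inversion formula and applying Plancherel's theorem, we obtain (i).

Finally, the characteristic values of $\mathcal H_1(\cdot,k_*)$ are isolated. By the operator version of Rouch\'e's theorem \cite{GS}, an isolated characteristic value of a holomorphic Fredholm family persists under small holomorphic perturbations. This gives $\sigma$ and $\hat v_z$ in (ii). Outside $[-2,2]$, equation \eqref{ray} reads $v_z''=\mathcal Kv_z$, which gives the exponential decay. The remaining bounds follow from \eqref{ray}, \eqref{ode} and \eqref{frozen}.
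\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations. arXiv:2611.26772.

\bibitem{CE} J. Cheng and N. Eun, Long-time behavior towards generic Riemann solutions for radiative Euler equations. arXiv:2610.41106.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$. arXiv:2308.12197.

\bibitem{FR} E. Frieman and M. Rotenberg, On hydromagnetic stability of stationary equilibria. {\it Rev. Mod. Phys.} {\bf 32} (1960), 898--902.

\bibitem{GS} I. C. Gohberg and E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e. {\it Math. USSR-Sb.} {\bf 13} (1971), 603--625.

\bibitem{GZZ} G. Gong, B. Zhu and J. Zhou, Global existence and optimal decay rate of the classical solution to 3-D radiative hydrodynamics with and without heat conductivity. arXiv:2204.00980.

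\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations. {\it Comm. Pure Appl. Math.} {\bf 53} (2000), 1067--1091.

\bibitem{Hor} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

\bibitem{How} L. N. Howard, Note on a paper of John W. Miles. {\it J. Fluid Mech.} {\bf 10} (1961), 509--512.

\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems. {\it Arch. Ration. Mech. Anal.} {\bf 58} (1975), 181--205.

\bibitem{KNN} S. Kawashima, Y. Nikkuni and S. Nishibata, Large-time behavior of solutions to hyperbolic-elliptic coupled systems. {\it Arch. Ration. Mech. Anal.} {\bf 170} (2003), 297--329.

\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang and P. Yu, Inevitable shock formation for 3-D compressible Euler flows. arXiv:2608.09843.

\bibitem{Lig} M. J. Lighthill, On sound generated aerodynamically. I. General theory. {\it Proc. Roy. Soc. London Ser. A} {\bf 211} (1952), 564--587.

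\bibitem{LCG} C. Lin, J.-F. Coulombel and T. Goudon, Shock profiles for non-equilibrium radiating gases. {\it Phys. D} {\bf 218} (2006), 83--94.

\bibitem{Maj} A. Majda, {\it Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}. Springer, 1984.

\bibitem{Sid} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids. {\it Comm. Math. Phys.} {\bf 101} (1985), 475--485.

\bibitem{Zeh} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems. I. {\it Comm. Pure Appl. Math.} {\bf 28} (1975), 91--140.

\bibitem{ZZ} J. Zhang and H. Zhao, Global regularity for a radiation hydrodynamics model with viscosity and thermal conductivity. arXiv:2204.04760.

\bibitem{ZhZ} H. Zhao and B. Zhu, Global smooth radially symmetric solutions to a multidimensional radiation hydrodynamics model. arXiv:2409.14701.

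\bibitem{Zhe} F. Zheng, Finite-time blowup of the Euler equation without forcing. arXiv:2610.02509. An exposition of: OpenAI, Finite time blowup for the Euler equation, manuscript.

\end{thebibliography}

\end{document}
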